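\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[textwidth=16.5cm,textheight=22cm]{geometry}

\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\wC}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title{Pseudo-Siegel bounds for all rational maps\\ and the Douady--Sullivan conjecture}
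\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Douady--Sullivan conjecture: every Siegel disk of a rational map is a Jordan domain. Likewise, every Herman ring is bounded by two Jordan curves. Nothing is assumed about the rotation number or the critical orbits. More precisely, every irrationally neutral fixed point of a rational map lies in a Mother Hedgehog, which is a closed disk, a hairy disk or a Cantor bouquet according as the rotation number is Herman, Brjuno but not Herman, or not Brjuno. The proof rests on a priori bounds for almost invariant disks, which we obtain from explicit quadratic differentials.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Inside a Siegel disk, a rational map is a rotation. The difficulty is to describe the place where the rotation stops. In the early 1980s, Douady and Sullivan conjectured that this place is always a Jordan curve~\cite{D83}. We prove their conjecture.

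\begin{MainTheorem}\label{thm:A}
Let $f$ be a rational map of degree at least two. Every Siegel disk of $f$ is a Jordan domain. Both boundary components of every Herman ring of $f$ are Jordan curves.
\end{MainTheorem}

Theorem~\ref{thm:A} is part of a description of the rotational dynamics around an arbitrary irrationally neutral point, linearizable or not, all the way out to the critical points. This description is given in Theorems~\ref{thm:B} and~\ref{thm:C}. It follows from the a priori bounds of Theorem~\ref{thm:D}.

\subsection{Boundaries of Siegel disks: history}

For rotation numbers of bounded type, the boundary is a quasicircle through a critical point. This is due to Douady, Ghys, Herman and \'Swi\k{a}tek for quadratic polynomials~\cite{D87}, to Zakeri for cubics~\cite{Za}, to Shishikura for all polynomials, and to Zhang for rational maps~\cite{Zh11}. The Jordan property for almost every rotation number was obtained by Petersen and Zakeri for quadratic polynomials~\cite{PZ04} and by Zhang for all polynomials~\cite{Zh12}. For quadratic polynomials of high type, Shishikura and Yang~\cite{SY} and Cheraghi~\cite{Ch} derived it from the Inou--Shishikura renormalization. The statement is not local: the Siegel disk of a germ can be bounded by a pseudo-circle~\cite{Cher}.

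Dudko and Lyubich~\cite{DL} introduced pseudo-Siegel disks and proved a priori bounds for all neutral quadratic polynomials. Lim~\cite[\S1.4]{Lim} has announced a proof, based on those bounds, of the quadratic case of Theorems~\ref{thm:A} and~\ref{thm:C}. Dudko, Luo and Zhang~\cite{DLZ} extended the bounds to Zakeri polynomials, that is, to limits of polynomials with all critical points on a Siegel boundary. Together with~\cite{BCR}, this gave the optimality of the Brjuno condition for polynomials. They left a priori bounds for general rational maps as an open problem. Their paper is our starting point, although the proofs below do not use its results.

\subsection{The Mother Hedgehog and the trichotomy}

Throughout, $f$ is a rational map of degree $d\ge2$ with
\[
f(0)=0,\qquad f'(0)=e^{2\pi i\theta},\qquad \theta\in\R\setminus\mathbb Q .
\]
Let $\Delta$ be the Siegel disk at $0$, with $\Delta=\emptyset$ if $f$ is not linearizable. As in~\cite{DLZ}, a \emph{hedgehog} is a nondegenerate continuum that contains $0$, has connected complement, and is mapped homeomorphically onto itself by $f$. Small hedgehogs were discovered by P\'erez-Marco~\cite{PM}.

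\begin{MainTheorem}[Mother Hedgehog]\label{thm:B}
There is a hedgehog $H$ with interior $\Delta$ and with the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item $H$ contains a critical point, and $\partial H=\omega(c)$ for every critical point $c\in H$.
\item Every hedgehog without critical points lies in $H$. Every hedgehog with a critical point contains $H$.
\item Every point of $H$ is recurrent. Of any two points of $\partial H$, one lies in the $\omega$-limit set of the other.
\end{enumerate}
\end{MainTheorem}

Call an upper semicontinuous function $\ell\colon\R/\Z\to[0,\infty)$ a \emph{hair function} if the sets $\{\ell=0\}$ and $\{\ell>0\}$ are dense and, whenever $0\le r\le\ell(t)$, there are sequences tending to $t$ from the left and from the right along which $\ell\to r$; compare~\cite{AO}. The Herman condition is recalled in \S\ref{ss:Herman}.

\begin{MainTheorem}[Trichotomy]\label{thm:C}
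There is a homeomorphism $\chi$ from $H$ onto a star
\[
\{re^{2\pi it}:0\le r\le R(t)\},\qquad \chi(0)=0,
\]
in which $f$ maps the ray of angle $t$ onto the ray of angle $t+\theta$. The critical points in $H$ are endpoints of rays. Moreover:
\begin{enumerate}[label=\upshape(\alph*)]
\item If $\theta$ is Herman, then $R\equiv1$ and $H=\overline\Delta$.
\item If $\theta$ is Brjuno but not Herman, then $\chi(\Delta)=\D$ and $R-1$ is a hair function. Thus $H$ is a hairy disk. There is no critical point on $\partial\Delta$.
\item If $\theta$ is not Brjuno, then $\Delta=\emptyset$ and $R$ is a hair function. Thus $H$ is a Cantor bouquet.
\end{enumerate}
\end{MainTheorem}

Cheraghi~\cite{Ch} proved this trichotomy, and the recurrence in Theorem~\ref{thm:B}, for maps of high type in the Inou--Shishikura class. He conjectured them for all rational maps. For polynomials, Theorems~\ref{thm:B} and~\ref{thm:C} give Conjecture~3 of~\cite{DLZ} and the existence part of its Conjecture~2.

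\subsection{Notations and conventions}

Since $0$ is not critical, it has a second preimage. We normalize so that $f(\infty)=0$.

Let $\|\cdot\|$ be the distance to $\Z$. Let $q_0$ be a large denominator of a convergent of $\theta$, and let $q_{n+1}$ be the least $q\ge1$ with $\|q\theta\|\le\|q_n\theta\|/1000$. We call $n$ the \emph{level} and put
\[
L_n=1/\|q_n\theta\|,\qquad a_n=L_{n+1}/L_n\ge1000,\qquad N=10^4 .
\]
The index $n$ is dropped when the level is fixed. Let $\tau_k\in[-L/2,L/2]$ be congruent to $k\theta L$ modulo $L$. The theory of continued fractions gives:
\begin{itemize}
\item $L_n/2<q_{n+1}\le1000L_n$;
\item $|\tau_k|\ge1$ for $0<|k|\le L/2$;
\item as $k$ runs through an interval of length $2L$, the $\tau_k$ meet every closed unit arc of $\R/L\Z$.
\end{itemize}

A \emph{hole of generation $T$} is a point $z\ne0$ with $f^k(z)=0$ for some $k\le T$. Let $X_T\subset\C$ be the complement in $\wC$ of these holes. For large $T$ it carries a hyperbolic metric $\sigma_T(z)|dz|$, which increases with $T$. Since $f^k(X_{T+k})\subset X_T$,
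\begin{equation}\label{eq:contract}
(f^k)^*\sigma_T\le\sigma_{T+k}.
\end{equation}

The constants $C$, $c$, and those implicit in $O(\cdot)$, $\asymp$ and the word ``bounded'', may depend on $f$ and on parameters fixed earlier. They never depend on the level. All statements are made for sufficiently large $n$, where the threshold may depend on the parameters of the statement. We write $w=x+iy$. Standard distortion estimates (A1)--(A6) are collected in the Appendix. We also use the fact that an open set on which some unbounded sequence of iterates converges locally uniformly lies in the Fatou set.

\subsection{Pseudo-Siegel bounds}

Choose $p=p_n\in[L,3L]$ with $\tau_p\in[1,2]$, and set
\begin{equation}\label{eq:Q}
g=f^{p},\qquad Q=\frac{g'(z)\,dz^2}{(g(z)-z)^2}.
\end{equation}
The trajectories of $Q$ near $0$ are closed and fill a half-infinite cylinder. We parametrize it by an $L_n$-periodic map $\Psi_n$ of the upper half-plane, the \emph{chart} of level $n$. The \emph{height} of $z=\Psi_n(w)$ is $\Im w$, and its \emph{scale} is $s_n(z)=|\Psi_n'(w)|$; we put $s_n(0)=0$. Let $\Omega_n(b)$ be the closed disk formed by $0$ and the points of height at least $b$. Our \emph{pseudo-Siegel disk} is $\Omega_n=\Omega_n(b_0)$, for a large constant $b_0$.

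\begin{MainTheorem}[A priori bounds]\label{thm:D}
There is $C$ such that for all large $n$:
\begin{enumerate}[label=\upshape(\roman*)]
\item for $0\le k\le NL_n$, the map $f^k$ is univalent on $\Omega_n$, and in the chart it is within $1/100$ of the translation by $\tau_k$;
\item some critical point of $f$ lies within $Cs_n(z)$ of a point $z\in\partial\Omega_n$;
\item for all $m\ge n$, every point of $\Omega_m$ lies within $Cs_n(z)$ of a point $z\in\Omega_n$.
\end{enumerate}
Moreover, $\max_{\Omega_n}s_n\to0$ and $\Omega_n\to H$ in the Hausdorff metric.
\end{MainTheorem}

\subsection{Outline of the paper}

In \S\ref{s:charts} we prove Theorem~\ref{thm:D}(i) by means of a Riccati equation. The differential~\eqref{eq:Q} is a M\"obius invariant relative of the vector fields used by Douady and Buff near parabolic points; see~\cite{PZ24}. Its advantage is that its cylinder can only end at a critical point of $g$.

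In \S\ref{s:typical} we deal with the critical orbits, about which we know nothing. In time $O(L)$ they visit $O(L)$ points, and $\partial\Omega_n$ consists of about $L$ unit arcs. We deduce that most of these arcs see boundedly many postcritical points. The counting adapts a lemma of Benjamini and Schramm~\cite{BS}, and the pullback argument is of the kind used in~\cite{Ma,CJY}.

In \S\ref{s:anti} we estimate the change of coordinates between consecutive charts. This replaces the sector renormalization of Yoccoz~\cite{Y95}. The estimates include a bound on spiraling, an issue singled out in~\cite{DLZ}.

The core of the paper is \S\S\ref{s:holes}--\ref{s:bounds}. We must exclude long fingers of $\Omega_m$ that stick out of $\Omega_n$. Following the general strategy of~\cite{DL}, we consider the level where the degeneration is worst. There the finger cannot be much longer in the metrics of deeper levels, so most of it stays far from new holes. An area count then forces two forward images of the finger to come close to each other. (Ye~\cite{Ye} uses the hyperbolic area of finitely punctured spheres in a related way to exclude wandering domains.) The two images form an arch over $\partial\Omega_n$, and the critical point prevents such an arch from being carried around the disk.

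In \S\S\ref{s:hedgehog}--\ref{s:Jordan} we identify $H$ with an inverse limit of half-cylinders under contracting maps, and read off its topology. This part is modelled on Cheraghi's approach~\cite{Ch}.

\subsection{Discussion}

Three limits of our statements should be noted. Conjecture~2 of~\cite{DLZ} also asserts uniqueness. Theorem~\ref{thm:B} shows that $H$ is the smallest hedgehog with a critical point, but we do not exclude a strictly larger one. We do not prove that $\chi$ extends to the sphere. Finally, our bounds hold from some level on, and this level depends on $f$, whereas the bounds of~\cite{DL,DLZ} are uniform over the families considered there.

\section{Pseudo-Siegel disks}\label{s:charts}

In this section we construct the charts, show that $f$ is almost a translation in them, and show that their scales tend to zero.

\subsection{The cylinder of $Q$}

The differential $Q$ does not depend on the M\"obius coordinate. Its zeros and simple poles are critical points of $g$. Write $\tau=\tau_p$. At $0$, the leading term of $Q$ is $-dz^2/(2z\sin(\pi\tau/L))^2$. Hence the trajectories near $0$ are closed and belong to a maximal cylinder of closed trajectories~\cite[\S\S7, 9]{St}. We check below that this cylinder is not infinite in both directions. So there is a univalent map $\psi_n\colon\D\to\wC$ with $\psi_n(0)=0$ and $\psi_n'(0)=r_n>0$ such that $\Psi(w)=\psi_n(e^{2\pi iw/L})$ parametrizes the cylinder and
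\[
\Psi^*Q=\kappa^2dw^2,\qquad \kappa=\frac{\pi}{L\sin(\pi\tau/L)} .
\]
The metric $|Q|^{1/2}$ is complete away from the poles of order at least two, so $\Psi$ extends continuously to $\R$. By maximality, there is $x_*\in\R$ such that $\Psi(x_*)$ is a zero or a simple pole of $Q$.

\begin{prop}\label{prop:chart}
There is $b_0\ge100$ with the following property. For $|k|\le NL$ there are univalent maps $F_k$ on $\{y>b_0/2\}$, commuting with each other and with $w\mapsto w+L$, such that $F_{-k}=F_k^{-1}$, $f^k\circ\Psi=\Psi\circ F_k$ for $k\ge0$, and
\begin{equation}\label{eq:Fk}
F_k(w)-w-\tau_k=O\big(\min\{y^{-1},(1+|\tau_k|)y^{-2}\}\big).
\end{equation}
This error and its derivative are smaller than $1/100$.
\end{prop}

\begin{proof}
Put $\Psi_g=g\circ\Psi$, so that $\Psi'\Psi_g'=\kappa^2(\Psi_g-\Psi)^2$. The $L$-periodic meromorphic function
\[
u=\frac{\Psi'}{\Psi_g-\Psi}+\frac{\Psi''}{2\Psi'}
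\]
does not change when $\Psi$ and $\Psi_g$ are postcomposed with the same M\"obius map. Differentiation gives
\[
u'=u^2-\kappa^2+\tfrac12S\Psi ,
\]
where $S$ is the Schwarzian derivative. At $i\infty$, the function $u$ tends to $u_\infty=\frac\pi L\cot\frac{\pi\tau}L\ge0.49$ and $S\Psi$ tends to $2\pi^2/L^2$. The Kraus--Nehari bound $|S\psi_n(\zeta)|\le6(1-|\zeta|^2)^{-2}$ gives $|S\Psi-2\pi^2/L^2|\le\frac32y^{-2}$. Therefore $v=u-u_\infty$ satisfies
\[
v'=2u_\infty v+v^2+e,\qquad |e|\le y^{-2}.
\]
Suppose that $|v|\le1/4$ on a horizontal line. At a point where $|v|$ is maximal on this line we have $\Re(\bar vv')=0$, so $2u_\infty|v|\le|v|^2+|e|$, and thus $|v|\le2y^{-2}$. By continuity in $y$, this bound holds for all $y\ge4$.

Fix $w$ with $y$ large, and let $\rho=\min(y,L/2)$. In the M\"obius coordinate in which $\Psi(w+\zeta)=\zeta+O(\zeta^3)$, we have $\Psi_g(w)=1/u(w)=\tau+O(\rho^{-2})$. By (A1), $\Psi_g(w)=\Psi(G(w))$ with $G(w)=w+\tau+O(\rho^{-2})$. By (A2),
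\[
G(w)=w+\tau+O(y^{-2}).
\]
If the cylinder were bi-infinite, this estimate would hold for every choice of the origin of heights. Then $G$ would be a translation and $g$ would have degree one. So that case does not occur.

By Cauchy's estimate, $G$ is injective above some bounded height $b$. Hence $g$, and with it every $f^k$ for $k\le p$, is injective on $\Omega_n(b)$. The map $\phi=f^k\circ\Psi$ satisfies $g\circ\phi=\phi\circ G$. So (A1) gives, for $y\ge2b$,
\begin{equation}\label{eq:pullQ}
\phi^*Q=\frac{\phi'(w)\phi'(G(w))G'(w)}{(\phi(G(w))-\phi(w))^2}\,dw^2=\frac{G'(w)}{(G(w)-w)^2}\big(1+O(\rho^{-2})\big)dw^2 .
\end{equation}
Comparing with $k=0$ and using (A2), we get $\phi^*Q/\Psi^*Q=1+O(y^{-2})$. Near $i\infty$ we have $\phi=\Psi\circ F_k$ with $F_k(w)=w+\tau_k+o(1)$, and $(F_k')^2=\phi^*Q/\Psi^*Q$. Integration extends $F_k$ to a half-plane of bounded height, with $F_k(w)=w+\tau_k+O(1/y)$. Composition and inversion give the same for $|k|\le NL$.

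Finally, let $e_k=F_k-w-\tau_k$. Since $F_k$ commutes with $G=F_p$,
\[
e_k(G(w))-e_k(w)=e_p(F_k(w))-e_p(w)=O\big((1+|\tau_k|)y^{-3}\big).
\]
The left side is $e_k'(w)(G(w)-w)+O(y^{-3})$. Integrating the resulting bound on $e_k'$ proves~\eqref{eq:Fk}. It remains to take $b_0$ large.
\end{proof}

We fix $b_0$, and write $\Omega_n=\Omega_n(b_0)$ and $\Omega_n^+=\Omega_n(b_0-10)$. Points of height greater than $b_0/2$ lie in $X_{NL}$, and in particular they are finite. The Koebe and Schwarz lemmas give, for $z,z'\in\Omega_n^+\setminus\{0\}$ and $k\le NL$,
\begin{equation}\label{eq:scale}
s(f^kz)\asymp|(f^k)'(z)|\,s(z),\qquad s(z')\le C\big(|z-z'|+s(z)\big),\qquad \sigma_{NL}(z)s(z)\le C .
\end{equation}
By Koebe's theorem and (A4), the functions $s$ and $\sigma_Ts$ for $T\le NL$ change by a bounded factor over a bounded distance in the chart.

\subsection{The special point and the size of the scales}

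The \emph{special point} of level $n$ is $z_*=\Psi(x_*+ib_0)$.

\begin{lem}\label{lem:special}
There is $D_0$ such that $f^{p}$ is not a univalent map from $B(z_*,D_0s(z_*))$ to $\C$.
\end{lem}

\begin{proof}
Suppose it is, and write $s=s(z_*)$. On the disk of half the radius, Koebe's theorem gives $|g'|\asymp1$ and $|g(z)-z|\le C(s+|z-z_*|)$, with constants independent of $D_0$. So a path from $z_*$ to the boundary of that disk has $|Q|^{1/2}$-length at least $c\log D_0$. The vertical path from $z_*$ to $\Psi(x_*)$ has length $\kappa b_0$. For large $D_0$, the critical point $\Psi(x_*)$ therefore lies in the disk, a contradiction.
\end{proof}

\begin{lem}\label{lem:small}
For every finite $0'\in f^{-1}(0)$, including $0'=0$, we have $s_n(z)=o(|z-0'|)$ as $n\to\infty$, uniformly on $\Omega_n^+\setminus\{0\}$.
\end{lem}

\begin{proof}
Suppose that $s_n(z_n)\ge c|z_n-0'|$ along a subsequence, where $z_n=\Psi_n(w_n)\to z_\infty$. It suffices to find a fixed $k\ge1$ with $|f^k(z_n)-z_n|<s_n(z_n)/10$ for large $n$. Indeed, Koebe's theorem then gives $|\tau_k|\le2$, whereas $|\tau_k|=\|k\theta\|L_n\to\infty$.

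If $z_\infty\in\{0',\infty\}$, replace $z_n$ by $f(z_n)$. Then $z_n\to0$ and $s_n(z_n)\ge c'|z_n|$, so any $k$ with $\|k\theta\|$ small enough will do.

Otherwise $s_n(z_n)\asymp1$, and we may assume that $\Psi_n(w_n+\cdot)$ converges on $B(0,10)$ to a univalent map. On the image $U$ of $B(0,5)$, a subsequence of $f^{p_n}$ converges to a nonconstant map whose image meets $U$. By the classification of periodic Fatou components, $U$ lies in a rotation domain. So some iterate $f^k$ is as close as we wish to the identity near $z_\infty$.
\end{proof}

\section{Typical positions and critical points}\label{s:typical}

Here we show that large disks around most points of $\Omega_n$ can be pulled back with bounded degree. We then locate a critical point of $f$ near $\partial\Omega_n$.

\subsection{Counting}

A \emph{row} is a sequence $z_k=f^k(z)$, where $z\in\Omega_n\setminus\{0\}$ and $k$ runs through an interval of length $L/2$ in $[0,NL]$. Write $B_k=B(z_k,s(z_k))$, and let $DB_k$ be the concentric disk with $D$ times the radius. In the chart, the points of a row have nearly the same height and are $0.9$-separated. So the disks $\frac1{20}B_k$ are disjoint.

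Given $R\ge2$, cut $\R/L\Z$ into $\lceil L/R\rceil$ arcs of length at most $R$. This divides the row into \emph{blocks} of at most $2R$ points. Since $|\Psi''/\Psi'|\le C/\min(y,L)$, two points of one block satisfy $s(z_l)\le R^Cs(z_k)$ and $|z_k-z_l|\le R^Cs(z_k)$. Sort the disks of a block into dyadic classes by radius, and compare areas within each class. We find that for $D\ge1$ and $v\in\C$,
\begin{equation}\label{eq:sparse}
\#\{k\text{ in a block}:v\in3DB_k\}\le CD^2\log R .
\end{equation}

\begin{lem}\label{lem:count}
For $D\ge1$ and $\eps>0$ there is $C_1$ with the following property. For every row, every finite multiset $V\subset\wC$ and every $\nu\ge1$, at most $\eps L+C_1|V|/\nu$ of the disks $DB_k$ contain $\nu$ or more points of $V$.
\end{lem}

\begin{proof}
Call such disks crowded. For a given block, let $\delta$ be a power of $2$ between $1/20$ and $1/10$ of its smallest radius $s(z_k)$. Each $DB_k$ in the block is covered by at most $C_2=C_2(R,D)$ dyadic squares of side $\delta$, all inside $2DB_k$. Call a dyadic square of any size \emph{heavy} if it contains at least $\nu/C_2$ points of $V$. Each crowded disk provides a heavy square of side $\delta$.

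Suppose the block has more than $5CD^2\log R$ crowded disks. By~\eqref{eq:sparse} they provide five distinct heavy squares. These lie in at most four dyadic squares of side $C(R,D)\delta$, so two of them have a common ancestor of at most that size. Their smallest common ancestor is \emph{branching}: it has two heavy children. Assign it to the block.

As the disks $\frac1{20}B_k$ are disjoint, a square is assigned to at most $C(R,D)$ blocks. A finite forest has fewer branching vertices than leaves, and there are at most $C_2|V|/\nu$ disjoint heavy squares. So the number of crowded disks is at most
\[
5CD^2\lceil L/R\rceil\log R+C(R,D)|V|/\nu .
\]
Now take $R$ large.
\end{proof}

Let $V_T$ be the multiset of points $f^j(c)$, where $c$ is critical and $1\le j\le T$. It has at most $2dT$ elements. By Lemma~\ref{lem:count}, for each $D$ there is $\nu=\nu(D)$ such that at least $99\%$ of the points $z$ of any row are \emph{$D$-typical} in the following sense: the disk $B(z,4Ds(z))$ contains at most $\nu$ points of $V_{NL}$ and no point of $V_{L/\nu}$.

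\subsection{Pullbacks}

\begin{lem}\label{lem:pull}
Let $z=\Psi(w)$ be $D$-typical, $B=B(z,Ds(z))$ and $k\le NL$. Let $U$ be a component of $f^{-k}(2B)$. Assume that either
\begin{enumerate}[label=\upshape(\alph*)]
\item $B$ contains a hole, or
\item $U$ contains $\Psi(F_{-k}(w))$.
\end{enumerate}
Then $U$ is a simply connected subdomain of $X_k$, and $f^k\colon U\to2B$ has degree at most $d^{\nu(D)}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:small}, the disk $4B$ omits $0$ and has spherical diameter $o(1)$. In particular $U\subset X_k$. Take an orbit $z_0\mapsto\dots\mapsto z_k=z$ with $z_0\in U$; in case (b), take the orbit in the chart. Pull $4B$ back along it, one step at a time. The current domain contains a critical value of $f$ at most $\nu$ times. At each such time, we first reduce the radius of the disk around $z$ by $Ds(z)/\nu$. We claim that the reduced domain has spherical diameter $o(1)$. It then contains at most one critical value, so the components of its preimage are simply connected, and the lemma follows by induction.

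To prove the claim, let $\phi$ be a Riemann map of $\D$ onto the current domain before the reduction, with $\phi(0)=z_j$. The map $f^{k-j}\circ\phi$ is proper onto a disk around $z$, of degree at most $d^\nu$. By (A3), the reduced domain lies in $\phi(\{|\zeta|\le\rho\})$ for a fixed $\rho<1$. The maps $\phi$ are univalent and omit $0$ and $\infty$, so they form a normal family. If the claim fails, then along a sequence of levels they converge to a nonconstant map $\phi_\infty$, and $f^{k-j}$ converges to a constant on $\phi_\infty(\D)$.

In case (a), the set $\phi_\infty(\D)$ lies in the Fatou set and contains an iterated preimage of $0$. So it is eventually mapped into a Siegel disk, where no sequence of iterates has a constant limit. In case (b), the Schwarz lemma and~\eqref{eq:scale} give $|\phi'(0)|\le CDs(z_j)=o(|z_j|)$, so $\phi_\infty$ is constant. Both cases are impossible.
\end{proof}

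The \emph{special row} is $z_k=f^k(z_*)$, $3L\le k\le3.5L$.

\begin{prop}\label{prop:crit}
There are $D_1$ and $\eps_0>0$ with the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item Let $z_k$ be a $D_1$-typical point of the special row, and let $U\ni z_*$ be the pullback of $2D_1B_k$ under $f^k$. Then $f^k$ has a critical point at bounded hyperbolic distance from $z_*$ in $U$.
\item Some critical point of $f$ is at bounded $\sigma_{\eps_0L}$-distance from $\partial\Omega_n$.
\item The map $F=F_{q_{n+1}}$ satisfies $\sup_{B(w,1)}|F-\mathrm{id}|\ge c$ whenever $\Im w=b_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U'\subset U$ be the pullback of $D_1B_k$ that contains $z_*$. If $f^k$ had no critical point in $U'$, it would be univalent there, and $U'$ would contain $B(z_*,cD_1s(z_*))$ by Koebe's theorem. Since $p\le k$, this contradicts Lemma~\ref{lem:special} for large $D_1$. Now (i) follows from Lemma~\ref{lem:pull} and (A3).

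For some $i<k$, the map $f^i$ sends this critical point to a critical point of $f$. Typicality gives $k-i>L/\nu(D_1)$. Since $f^i(U)\subset X_{k-i}$ and $f^i(z_*)$ has height within $1/100$ of $b_0$, we obtain (ii).

Suppose that (iii) fails along a sequence of levels. By Montel's theorem, $F-\mathrm{id}\to0$ on bounded neighborhoods of $w$. As $F$ commutes with the maps $F_j$, the same holds around every point of the line $y=b_0$. Put $m=7q_{n+1}\in[k,NL]$, and use the affine coordinate in which $B_k=\D$. Then $f^m\to\mathrm{id}$ near $0$.

Let $\phi$ be a Riemann map of $\D$ onto the pullback of $2D_1B_k$ under $f^m$ along the chart, normalized so that $\phi(0)$ is the preimage of $z_k$ in the chart. By Lemma~\ref{lem:pull}, $f^m\circ\phi=2D_1\mathcal B$ for a Blaschke product $\mathcal B$ of bounded degree. The Schwarz lemma gives $|\phi'(0)|\asymp1$. In the limit $2D_1\mathcal B=\phi$, so the limit of $\mathcal B$ is univalent. On the other hand, $f^{m-k}$ maps the pullback of $D_1B_k$ onto $U'$. So by (A3), $\mathcal B$ has a critical point in a fixed compact subset of $\D$. This is a contradiction.
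\end{proof}

\section{Antirenormalization coordinates}\label{s:anti}

In this section we compare the charts of levels $n$ and $n+1$. Objects of level $n+1$ carry a tilde, and $a=a_n$.

First, if $z\in\Omega_n^+\cap\Omega_{n+1}^+$ has height $y$ at level $n+1$, then
\begin{equation}\label{eq:K}
s_{n+1}(z)\le\frac{20}{\min(y,a)}\,s_n(z)\le\tfrac12s_n(z).
\end{equation}
Indeed, $f^{q_n}$ moves $z$ by about $a$ in the chart of level $n+1$. By Koebe's theorem, $|f^{q_n}(z)-z|\ge\frac1{16}\min(y,a)s_{n+1}(z)$. In the chart of level $n$ it moves $z$ by about $1$, so $|f^{q_n}(z)-z|\le\frac54s_n(z)$.

Near $i\infty$ we can write $\Psi_{n+1}=\Psi_n\circ Y_n$, where
\begin{equation}\label{eq:gamma}
Y_n(w)=w/a_n+i\gamma_n+o(1),\qquad r_{n+1}=r_ne^{-2\pi\gamma_n/L_n}.
\end{equation}

\begin{prop}\label{prop:Y}
There is $b_1>b_0$ such that $Y=Y_n$ extends univalently to $\{y\ge b_1-1\}$, with $\Im Y\ge b_0+1$ and $|Y'|\le1/2$. Put $\eta(y)=\eta_n(y)=\min_x\Im Y(x+iy)$. Then, for $y'\ge y\ge b_1$:
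\begin{enumerate}[label=\upshape(Y\arabic*)]
\item $\Re Y(w)=x/a+O(1)$. If $y\ge a$, then $\Im Y(w)=y/a+\gamma_n+O(1)$.
\item $\eta$ is increasing and concave, and
\[
c\log\min(y,a)-C\le\eta(y)-y/a\le C\log\min(y,a)+C .
\]
\item $-C\le\Im Y(x+iy')-\Im Y(x+iy)\le\eta(y')-\eta(y)+C$.
\item Let $\Im W\ge b_0-1$. If $\Im W$ is bounded, or if $W\notin Y(\{y>b_1\})$, then $W$ is at bounded distance from the curve $Y(\R+ib_1)$. At a lowest point of this curve, $|Y'|\asymp1$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: large heights.}
At level $n+1$, the map $g=f^{p_n}$ reads $w+a\tau+O(a/y^2)$, by~\eqref{eq:Fk}. The computation~\eqref{eq:pullQ} and (A2) give $\tilde\Psi^*Q=(\kappa/a)^2(1+O(a^2/y^2))dw^2$ for $y\ge C_1a$. By integration, $Y$ extends univalently to this half-plane, and
\begin{equation}\label{eq:lin}
Y(w)=w/a+i\gamma_n+O(a/y).
\end{equation}
We have $\gamma_n\ge-C$. Otherwise $\Psi=\tilde\Psi\circ Y^{-1}$ would extend across $\R$, and $\Psi(x_*)$ would be a regular point of $Q$. By enlarging $C_1$, we can therefore make $\Im Y$ as large as we wish for $y\ge C_1a$.

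Let $a_*$ be a large constant, and take $b_1>C_1a_*+1$. If $a\le a_*$, then~\eqref{eq:lin} holds on the whole half-plane in question. In Steps 2 and 3 we assume $a>a_*$.

\step{Step 2: a differential equation.}
Fix $x$, and put $W(y)=Y(x+iy)$. One of the maps $F_{\pm q_n}$ has the form $G_1(w)=w+1+O(y^{-2})$. Take the strip between the vertical half-line over $x/a$ and its $G_1$-image, and glue its sides by $G_1$. The result is quasiconformally a half-cylinder. Uniformizing it and extending by the dynamics, we obtain a univalent map $\Theta$ on the cone $\{\Im w>b_0+|\Re w-x/a|\}$ with $\Theta\circ G_1=\Theta+1$. On a narrower cone, Koebe's estimates and Taylor's formula give
\[
2=\Theta(G_1(w))-\Theta(G_1^{-1}(w))=\Theta'(w)\big(2+O(y^{-2})\big).
\]
After adding a constant, $\Theta(w)=w+O(1/y)$ there.

The map $F=F_{q_{n+1}}$ commutes with $G_1$. Hence $\Theta F\Theta^{-1}(w)=w+E(e^{2\pi iw})$, where $E$ is holomorphic and bounded on a fixed disk and $|E(0)|=1/a$. By Proposition~\ref{prop:crit}(iii), no sequence of these functions tends to zero. So on a smaller fixed disk,
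\[
E(\zeta)=E_0(\zeta)\prod_{i=1}^l(\zeta-\zeta_i),\qquad l\le C,\quad 0<|\zeta_i|<1,\quad|E_0|\asymp1,\quad|E_0'|\le C .
\]
Put $M(r)=\prod\max(r,|\zeta_i|)$. Then $|E(\zeta)|\le CM(|\zeta|)$ and $M(0)\asymp1/a$. Every curve from the circle of radius $r$ to $0$ contains a point where $|E|\ge cM(r)$: take a point whose modulus lies in $[r/2,r]$ and is $cr$-far from all the $|\zeta_i|$.

Raise the vertex of the narrower cone by a bounded amount, so that the factorization applies on it. Continue $W(y)$ downwards from $y=C_1a$ for as long as $y\ge a_*$ and $W(y)$ stays at distance at least $1$ from the complement of the cone. Put $\zeta(y)=\exp(2\pi i\Theta(W(y)))$. At level $n+1$, the map $f^{q_{n+1}}$ is $w\pm1+O(y^{-2})$. By~\eqref{eq:K}, the map $\Theta\circ Y$ is defined and univalent on a disk of radius $c\min(y,a)$ around $x+iy$. Koebe's theorem and~\eqref{eq:K} give
\begin{equation}\label{eq:ode}
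\frac{\zeta'(y)}{\zeta(y)}=\mp2\pi E(\zeta(y))\big(1+O(1/a_*)\big),\qquad|E(\zeta(y))|\le\frac C{\min(y,a)} .
\end{equation}
Apply the second bound along the curve $\zeta([y,\infty))$. We get
\begin{equation}\label{eq:M}
M(|\zeta(y)|)\le\frac C{\min(y,a)},\qquad\text{and hence}\qquad\Im W(y)\ge c\log\min(y,a)-C .
\end{equation}

Next we bound the winding of $\zeta(y)$ for $y\le C_1a$. Fix a large $A$. Let $\mathcal A(A)$ be the union of the disk $|\zeta|\le\min|\zeta_i|$ and the annuli $A^{-1}\le|\zeta/\zeta_i|\le A$. On each piece of $\mathcal A(2A)$, the function $M$ is comparable to a constant $M_0$. By~\eqref{eq:M}, the curve visits this piece only at times $y\le C/M_0$, and there $|\zeta'/\zeta|\le CM_0$. So the part of the curve in $\mathcal A(2A)$ has bounded length in the metric $|d\zeta/\zeta|$. It follows that the rest of the curve is covered by boundedly many arcs that avoid $\mathcal A(A)$.

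On each of these arcs, $E(\zeta)$ is a monomial of degree $j\ge1$ up to a small relative error, provided $A$ and $a_*$ are large. By~\eqref{eq:ode}, the derivative of $\zeta^{-j}$ has an almost constant direction, so $\arg\zeta$ varies by at most $2\pi$ on the arc. Thus $\Re W(y)=x/a+O(1)$.

The constants here do not grow with $a_*$. For large $a_*$, this estimate and~\eqref{eq:M} keep $W(y)$ well inside the cone, so the continuation reaches $y=a_*$. This proves the extension of $Y$, statement (Y1), and the lower bound in (Y2); between the heights $a$ and $C_1a$ we use~\eqref{eq:K}. The lower bound tends to infinity with $y$, uniformly in $a$. We now fix $b_1$ so that $\Im Y\ge b_0+1$ for $y\ge b_1-1$. The function $\eta$ is concave by the three lines theorem, and it is increasing because it tends to $+\infty$.

\step{Step 3: proof of (Y3).}
Fix a small $\eps>0$. For heights above $\eps a$, we have $\Im Y=\eta+O(1)$ by~\eqref{eq:K} and~\eqref{eq:lin}. So it suffices to treat $y\le y'\le\eps a$.

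Take a vertical half-line on whose lower end the minimum $\eta(y')$ is attained, and move its $Y$-image into our cone by some $F_k$ with $k\le2L$. The bound $|E|\le C/y'$ holds along the resulting curve. Hence $M(\rho)\le C/y'$ for $\rho=e^{-2\pi\eta(y')}$, and
\[
M(\eps\rho)\le\max\{M(0),\eps M(\rho)\}\le C\eps/y' .
\]
If $|\zeta|\le\eps\rho/2$ at some time in $[b_1,y']$, then by~\eqref{eq:ode}, $\log\zeta$ moves by less than $1/2$ during this whole interval. Otherwise $\Im W\le\eta(y')+C$ on the whole interval. Since always $\Im W(y)\ge\eta(y)$, both alternatives give (Y3).

\step{Step 4: $\eta(b_1)$ is bounded.}
Suppose that $h=\eta(b_1)$ is large. By~\eqref{eq:K}, $Y$ extends to $y\ge b_0-10$ with $\Im Y\ge h/2$. For $0\le k\le4\tilde L$, let $W_k$ be the level $n$ coordinate of $f^k(\tilde z_*)$, and let $\delta_k$ be the value of $s_{n+1}/s_n$ at this point. The disks $B(W_k,\delta_k/20)$ have bounded overlap in $\C/L\Z$. Integrating $y^{-2}$ over them gives
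\[
\sum_k\delta_k^2(\Im W_k)^{-2}\le CL/h .
\]
Put $q=q_{n+1}\asymp L$. Any $q$ consecutive terms of this sum are comparable, by Proposition~\ref{prop:chart} at both levels. Therefore
\begin{equation}\label{eq:sum}
\sum_{jq\le3\tilde L}\delta_{jq}^2(\Im W_{jq})^{-2}\le C/h .
\end{equation}
Put $e=F-\mathrm{id}$. Then $|e(W_k)|\asymp\delta_k$ and $e'=O(y^{-2})$. So for any fixed $A$ and large $h$, we have $|e|\asymp\delta_k$ on $B(W_k,A\delta_k)$, with constants independent of $A$. Estimate (A1), applied to $F$ at the points $w$ and $F(w)$, says that
\[
F^*\omega=\big(1+O(|e|^2y^{-2})\big)\,\omega,\qquad\text{where }\omega=F'e^{-2}dw^2 .
\]
Using~\eqref{eq:sum}, we find by induction on $j$ that on $B(W_0,cA\delta_0)$,
\[
|(F^j)'|\asymp|e\circ F^j|/|e|\asymp\delta_{jq}/\delta_0,
\]
and that $F^j$ maps this disk into $B(W_{jq},A\delta_{jq})$ modulo $L$. Write $p_{n+1}=jq+k$ with $0\le k<q$. We conclude that $f^{p_{n+1}}$ is finite and univalent on $B(\tilde z_*,c'As_{n+1}(\tilde z_*))$. For large $A$ this contradicts Lemma~\ref{lem:special}.

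The upper bound in (Y2) now follows by integrating~\eqref{eq:K} and using (Y1).

\step{Step 5: proof of (Y4).}
The maps $F_k$ show that the curve $Y(\R+ib_1)$ is invariant under real translations up to a bounded error. By Step 4 it descends to a bounded height. If $W\notin Y(\{y>b_1\})$, the curve also meets the vertical half-line above $W$. So in both cases it has a point of height $\Im W+O(1)$, and hence it passes near $W$.

Let $Y(w)$ be a lowest point of the curve. By (Y2), $\Im Y(w+iC)\ge\Im Y(w)+1$ for a large $C$. Koebe's theorem gives $|Y'(w)|\ge c$.
\end{proof}

Let $\HH_n$ be the half-cylinder $\{y\ge b_0\}/L_n\Z$, compactified by the point $i\infty$. Put $w^\uparrow=x+i\max(y,b_1)$ and
\[
P_n\colon\HH_{n+1}\to\HH_n,\qquad P_n(w)=Y_n(w^\uparrow).
\]
This map is $\frac12$-Lipschitz. A \emph{chain} is a finite sequence of points $w_j\in\HH_j\setminus\{i\infty\}$ with $w_j=P_j(w_{j+1})$. Let $\lambda_j$ be the $\Psi_j$-image of the vertical segment from $w_j^\uparrow$ down to $w_j$. It runs from $\Psi_{j-1}(w_{j-1})$ to $\Psi_j(w_j)$, it is a point if $\Im w_j\ge b_1$, and its $\sigma_{NL_j}$-length is bounded.

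\section{Holes and arches}\label{s:holes}

We show that holes of generation $10L$ occur near every point of $\partial\Omega_n$, at the scale $s_n$. We then prove the Arch Lemma, which is the topological input for the a priori bounds.

\subsection{Holes along the boundary}

\begin{prop}\label{prop:holes}
We have $\sigma_{10L_n}s_n\asymp1$ on $\partial\Omega_n$.
\end{prop}

\begin{proof}
The upper bound is in~\eqref{eq:scale}. Let $\underline e_n(T)$ and $\overline e_n(T)$ be the minimum and the maximum of $\sigma_Ts_n$ on $\partial\Omega_n$, and put $e_n=\underline e_n(10L_n)$. It suffices to prove that $e_n\ge c\sqrt{e_{n-1}}$.

Within $2L$ iterates, every point of $\partial\Omega_n$ comes to chart distance $1$ from any other. So~\eqref{eq:contract} gives $\underline e_n(T+2L)\ge c\,\overline e_n(T)$ for $T\le8L$. By the last assertion of (Y4), $\overline e_n(10L_{n-1})\ge ce_{n-1}$. Hence
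\[
\underline e_n(3L)\ge ce_{n-1},\qquad e_n\ge c\,\overline e_n(7L).
\]
We may assume that $\overline e_n(3L)$ is below a small constant of our choice, since otherwise $e_n\ge c$.

Divide the special row into blocks, with $R$ large. By (A5), the holes of generation $3L$ in the disks $2D_1B_k$ of one block all lie in a single disk, smaller than every $B_k$ of the block. By~\eqref{eq:sparse}, most of the disks $2D_1B_k$ contain no such hole. Choose one of them with $z_k$ typical, and let $U$ be as in Proposition~\ref{prop:crit}(i). Then $U\subset X_{7L}$.

The conformal radius of $U$ at $z_*$ is $O(s(z_*))$. So by (A4), the critical point of $f^k$ found in that proposition is at $\sigma_{7L}$-distance $O(\overline e_n(7L))$ from $z_*$. A self-map of $\D$ with a double zero at $0$ has hyperbolic derivative $O(|\zeta|)$ at $\zeta$. Apply this to a lift of $f^k\colon X_{7L}\to X_{3L}$. We get $\underline e_n(3L)\le C\,\overline e_n(7L)^2$, as required.
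\end{proof}

\begin{cor}\label{cor:holes}
Let $z\in\partial\Omega_n$.
\begin{enumerate}[label=\upshape(\roman*)]
\item There is a hole of generation $10L$ within $Cs(z)$ of $z$.
\item If $|z'-z|\le|z|$, then $\sigma_{10L}(z')\ge c/(|z'-z|+s(z))$.
\item For every $D$ there is $D'$ such that the $\sigma_{10L}$-ball of radius $D$ around $z$ lies in $B(z,D's(z))$, is disjoint from $\Omega_n(D')$, and contains at most $D'$ points of any row that starts on $\partial\Omega_n$.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (i) is the Schwarz lemma. For (ii), put $\rho=|z'-z|+s(z)$. As $\partial\Omega_n$ surrounds $0$, it has a subarc of diameter at least $\rho/2$ in $B(z,\rho)$. On this subarc $\sigma_{10L}\ge c/\rho$, by~\eqref{eq:scale}. Now apply (A5).

The first assertion of (iii) follows from (ii) and Lemma~\ref{lem:small}. A point $z'$ of height $y\in[2b_0,D']$ is within $Cys(z')$ of $\partial\Omega_n$. So $\sigma_{10L}(z')s(z')\ge c/y$ by (ii) and~\eqref{eq:scale}, with $c$ independent of $D'$. This gives the second assertion. The third follows by comparing hyperbolic areas, since the disks $\frac1{20}B_k$ are disjoint and have definite area and bounded diameter.
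\end{proof}

\subsection{The Arch Lemma}

\begin{lem}\label{lem:alpha}
There is a path $\alpha=\alpha_n$ of bounded $\sigma_{NL_n}$-length from a point $z_\alpha\in\partial\Omega_n$ to a critical point of $f$.
\end{lem}

\begin{proof}
Fix $r$ with $1000^r\eps_0\ge N$. Proposition~\ref{prop:crit}(ii) at level $n+r$ gives a path of bounded $\sigma_{NL_n}$-length from a critical point to $\partial\Omega_{n+r}$. Continue it backwards along the arcs $\lambda_{n+r},\dots,\lambda_{n+1}$ of the chain of its endpoint. The path now ends in $\Omega_n$. It meets $\partial\Omega_n$, because $\Omega_n$ contains no critical point.
\end{proof}

Let $I_\alpha$ be the vertical arc of the chart from $0$ to $z_\alpha$. Perturb $\alpha$ and $z_\alpha$ so that the path $f(I_\alpha\cup\alpha)$ avoids the critical values except at its ends. At least two lifts of this path under $f$ end at the critical point, and only one lift starts at $0$. So there is a continuum $J$, made of two lifts, such that
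\[
0\in J,\qquad 0'\in J\text{ for some }0'\in f^{-1}(0)\setminus\{0\},\qquad f(J)=f(I_\alpha\cup\alpha).
\]
By Corollary~\ref{cor:holes}, $f(\alpha)$ avoids $\Omega_n(b_2-2)$ for some constant $b_2$. Since $f$ is injective on $\Omega_n$, we get $J\cap\Omega_n(b_2-1)\subset I_\alpha$. Put
\[
Z=Z_n=f(\Omega_n\cup\alpha).
\]

\begin{lem}[Arch Lemma]\label{lem:arch}
For every $D$ there is $D'$ with the following property. Let $A$ be a path from $\Psi(w)$ to $\Psi(w')$, where $w$ and $w'$ have heights in $[b_0,D]$. Suppose that $A$ consists of at most $D$ subarcs, each of which is either
\begin{itemize}
\item \emph{short:} its $\sigma_{20L}$-length is at most $D$, or
\item \emph{free:} its images under $f^k$, $0\le k\le3L$, avoid $Z$.
\end{itemize}
If $n$ is large in terms of $D$ and of the total $\sigma_{20L}$-length of $A$, then $\dist(w,w')\le D'$ in $\HH_n$.
\end{lem}

The point is that $D'$ does not depend on the length of the free subarcs.

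\begin{proof}
Constants in this proof may depend on $D$. Adding two short vertical arcs, we may assume that $w$ and $w'$ have height $b_2$. Let $\ell=\dist(w,w')\le L/2$. Close up $A$ by each of the two horizontal arcs between $w$ and $w'$. This gives two loops $\Gamma^\pm$. Put $\phi(z)=z/(z-0')$, or $\phi(z)=z$ if $0'=\infty$. For $0\le k\le2L$, let $m_k^\pm$ be the winding number of $\phi\circ f^k(\Gamma^\pm)$ around $0$. Then $|m_k^+-m_k^-|=1$.

These integers do not depend on $k$. Indeed, by Corollary~\ref{cor:holes}(iii) and Lemma~\ref{lem:small}, $\arg\phi$ varies by $o(1)$ along $f^k(A)$, and $(\log\phi\circ\Psi)'=o(1)$. So for suitable lifts of $w$ and $w'$, the number $2\pi m_k^\pm$ is within $o(1)$ of the value at $t=\tau_k$ of
\[
t\mapsto\arg\phi\Psi(w+t)-\arg\phi\Psi(w'+t).
\]
This function is $L$-periodic with derivative $o(1)$, and the $\tau_k$ are $1$-dense.

Choose the sign with $m_k^\pm\ne0$. The function $\log\phi$ has a single-valued branch off $J$, so $f^k(\Gamma^\pm)$ meets $J$ for every $k\le2L$. For at least $\ell/2-C$ values of $k$, the image of the horizontal arc misses $I_\alpha$, and hence misses $J$. For these $k$, the path $f^{k+1}(A)$ meets $f(I_\alpha\cup\alpha)\subset Z$. This can only happen on a short subarc.

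Merge adjacent short subarcs, and let $A'$ be one of the resulting arcs. It remains to bound the number of $k$ for which $f^{k+1}(A')$ meets $f(I_\alpha\cup\alpha)$. Put $K=\lfloor2L\rfloor+1$. The arc $f^K(A')$ has bounded $\sigma_{10L}$-length, and each of its ends either has bounded height or lies outside $Z$. By Corollary~\ref{cor:holes}(iii), it avoids $\Omega_n(C)$ for some $C$. For each $k$ in question it meets $f^{K-k}(I_\alpha\cup\alpha)$. So it is at bounded $\sigma_{10L}$-distance from $f^{K-k}(z_\alpha)$. These points belong to five rows, and Corollary~\ref{cor:holes}(iii) bounds their number.
\end{proof}

\section{A priori bounds}\label{s:bounds}

Each arc $\lambda_j$ of a chain is bounded at its own level. We now show that all the deeper arcs together are bounded as well.

\begin{thm}\label{thm:bound}
There are $\Lambda$ and $n_0$ such that for every chain $(w_j)_{n\le j\le m}$ with $n\ge n_0$, the path $\lambda=\lambda_n\lambda_{n+1}\cdots\lambda_m$ has $\sigma_{20L_n}$-length at most $\Lambda$.
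\end{thm}

\begin{proof}
Write $\sigma^j=\sigma_{20L_j}$, and let $\Lambda_j$ be the $\sigma^j$-length of $\lambda_j\cdots\lambda_m$. Suppose that $\Lambda_n>\Lambda$. We will choose a large constant $A$, then $\Lambda$, then $n_0$. The other constants in the proof do not depend on these three unless indicated.

Replace $n$ by the last index at which $\Lambda_j$ is maximal. Then $\lambda_n$ is not a point, so $\lambda$ starts at a point $z$ of height $b_1$. Since $\Lambda_j\le\Lambda_n$, we have for $j>n$
\begin{equation}\label{eq:gain}
\int_{\lambda_j\cdots\lambda_m}(\sigma^j-\sigma^n)\ \le\ \int_{\lambda_n\cdots\lambda_{j-1}}\sigma^n\ \le\ C(j-n).
\end{equation}
Note that $NL_n\le20L_{n+1}$. So the $\sigma_{NL}$-length of any subarc of $\lambda$ exceeds its $\sigma^n$-length by at most $C$. As usual $L=L_n$ and $s=s_n$.

\step{Step 1: exposed points are close to new holes.}
Call $u\in\lambda$ \emph{exposed} if $f^k(u)\in Z$ for some $k\le30L$. We claim that if $u\in\lambda_i$ is exposed and $i>n$, then for some $j\in(n,i]$,
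\begin{equation}\label{eq:exposed}
\text{$u$ is at $\sigma^n$-distance at most $C2^{-c(j-n)}$ from a hole of generation $20L_j$.}
\end{equation}
Moreover, we can take $j=n+1$ if $f^k(u)\in\partial Z$.

Let $l$ run through $[30L,30.5L]$. We first find a row $(z'_l)$ with two properties. The point $f^l(u)$ is within $Cs(z_l')$ of $z_l'$. For some $j\in(n,i]$, there is a hole of generation $10L_j$ within $C2^{-(j-n)}s(z'_l)$ of $f^l(u)$.

Suppose that $f^k(u)\in f(\partial\Omega_n\cup\alpha)$; this includes the case of $\partial Z$. Then we take the orbit of the corresponding point of $\partial\Omega_n$, or that of $z_\alpha$. Corollary~\ref{cor:holes} gives both properties with $j=n+1$.

Otherwise $f^k(u)\in f(\Omega_n)$, and we take $z'_l=f^l(u)$. At level $i$, this point has height at most $b_1+1$. Let $j\in(n,i]$ be the first level with $z'_l\notin\Omega_j(b_1+2)$. By (Y4), the level $j-1$ coordinate of $z'_l$ is at bounded distance from $Y_{j-1}(\R+ib_1)$. By Corollary~\ref{cor:holes}(i) at level $j$, there is a hole of generation $10L_j$ within $Cs_{j-1}(z'_l)$ of $z'_l$. Finally, $s_{j-1}(z_l')\le2^{-(j-1-n)}s(z'_l)$ by~\eqref{eq:K}.

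Now fix a large $D$, and choose $l$ so that $z_l'$ is $D$-typical. Apply Lemma~\ref{lem:pull}(a) to the component $U\ni u$ of the preimage under $f^l$. We have $U\subset X_l\subset X_{20L}$, and $10L_j+l\le20L_j$. So (A3) gives~\eqref{eq:exposed}.

\step{Step 2: there are few bad pieces.}
By (A6), $\sigma^j/\sigma^n-1\ge c2^{c(j-n)}$ at a point that satisfies~\eqref{eq:exposed}. By~\eqref{eq:gain}, the exposed part of $\lambda$ has $\sigma^n$-length at most
\[
C+C\sum_{j>n}(j-n)2^{-c(j-n)}\le C' .
\]
Cut $\lambda$ into \emph{pieces} of $\sigma^n$-length $1$; the last one may be shorter. Call a piece \emph{bad} if it contains an exposed point, or if it comes within $\sigma^n$-distance $10$ of a hole of generation $20L_{n+1}$.

A piece with both exposed and unexposed points has an iterate that meets $\partial Z$. So a bad piece beyond $\lambda_n$ is either entirely exposed, or at bounded distance from a hole of generation $20L_{n+1}$. A piece of length $1$ of the second kind contributes a definite amount to~\eqref{eq:gain} for $j=n+1$. Hence the number of bad pieces is bounded.

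\step{Step 3: most images of $\lambda$ are long.}
Let $\lambda'$ be the initial part of $\lambda$ of $\sigma^n$-length $\Lambda$. Consider the row $z_k=f^k(z)$, $20L\le k\le20.5L$. We claim that if $\Lambda$ is large in terms of $A$, then $f^k(\lambda')$ leaves $AB_k$ whenever $z_k$ is $A$-typical.

Suppose it does not. The disk $AB_k$ contains a hole of generation $10L$. By Lemma~\ref{lem:pull} and (A3), all of $\lambda'$ is within $\sigma^n$-distance $C(A)$ of a hole of generation $31L$. By (A6), the left side of~\eqref{eq:gain} for $j=n+1$ is then at least $c(A)(\Lambda-C)$. This is impossible for large $\Lambda$.

\step{Step 4: two images come close.}
Let $V\subset\C$ consist of $0$, the finite points of $V_{21L}$, the points $z_k$, and the points $\Psi(j+ib_1)$ for integers $0\le j\le L$. By the Gauss--Bonnet formula, $\C\setminus V$ has hyperbolic area $O(L)$. Put $\delta(v)=\dist(v,V)$. For a large constant $A_0$, call $v\notin V$ \emph{thick} if $V\cap B(v,A_0\delta(v))$ has diameter at least $\delta(v)/A_0$. For thick $v$, comparison with a twice punctured plane shows that $B(v,\delta(v)/10)$ has hyperbolic area at least $c$.

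Let $z_k$ be $A$-typical. For each $\rho=100^js(z_k)\le As(z_k)/10$ with $j\ge1$, choose a subarc of $f^k(\lambda')$ that crosses the annulus $\rho\le|v-z_k|\le10\rho$ and stays inside it. Each such arc contains a thick point. Otherwise the cluster $V\cap\overline B(v,2\delta(v))$ would be locally constant along the arc, hence constant. At one end $v$ of the arc we would then have $2\rho\le\delta(v)\le10\rho$. So $V\cap B(v,2A_0\rho)$ would have diameter at most $10\rho/A_0$. But by~\eqref{eq:scale}, one of the points $\Psi(j'+ib_1)$ is at distance between $\rho$ and $C\rho$ from $z_k$. For large $A_0$ this is a contradiction.

The $f^k$-image of a bad piece has bounded $\sigma_{10L}$-length. By Corollary~\ref{cor:holes}(ii), it meets boundedly many of the annuli, and we discard those. For each typical $k$, we are left with at least $c\log A$ thick points whose disks $B(v,\delta(v)/10)$ are disjoint. There are at least $L/4$ typical $k$. By the area bound, some point lies in such disks for $c\log A$ different values of $k$.

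Among these values there are $k$ and $l$ with $|\tau_{k-l}|\ge c\log A$. Let $v=f^k(u)$ and $v'=f^l(u')$ be the corresponding thick points. Here $u,u'\in\lambda'$ lie on pieces that are not bad. We may assume $\delta(v)\ge\delta(v')$, so that $|v-v'|\le\delta(v)/5$.

\step{Step 5: the arch.}
The disk $B(v,\delta(v))$ contains neither $0$ nor a critical value of $f^k$. So it lifts univalently, at $u$, into $X_k\subset X_{20L}$. The lift of the segment $[v,v']$ has $\sigma^n$-length at most $1$. Since $u$ is not on a bad piece, (A6) shows that its $\sigma_{NL}$-length is at most $2$. Hence $[v,v']$ has $\sigma_{20L}$-length at most $2$.

Follow $f^k(\lambda')$ from $z_k$ to $v$, then the segment $[v,v']$, and then $f^l(\lambda')$ back to $z_l$. This path has $\sigma_{20L}$-length at most $2\Lambda+C$. The segment and the images of the bad pieces are boundedly many short arcs. The arcs between them are free, since they come from unexposed points. If $n_0$ is large, the Arch Lemma gives $|\tau_{k-l}|\le C$, with $C$ independent of $A$ and $\Lambda$. For large $A$ this contradicts Step 4.
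\end{proof}

For a chain as in the theorem, put $z_j=\Psi_j(w_j)$. Let $j>n$ be the first index, if any, for which $\lambda_j$ is not a point. Then $z_n$ has height $b_1$ at level $j$, and $s_j(z_n)\le s_n(z_n)$. Theorem~\ref{thm:bound} and Corollary~\ref{cor:holes}(iii) at level $j$ give
\begin{equation}\label{eq:cauchy}
|z_m-z_n|\le Cs_n(z_n)\qquad\text{for all }m\ge n\ge n_0 .
\end{equation}
In particular, the disks $\Omega_m$ are uniformly bounded, and $\max_{\Omega_n}s_n\to0$ by Lemma~\ref{lem:small}. Together with Proposition~\ref{prop:chart} and Lemma~\ref{lem:alpha}, this proves Theorem~\ref{thm:D}, except for the convergence to $H$.

\section{The Mother Hedgehog}\label{s:hedgehog}

We now construct $H$, decompose it into rays, locate the Siegel disk in it, and prove Theorem~\ref{thm:B}.

\subsection{Threads}

Let $\M$ be the inverse limit of the system $(\HH_n,P_n)_{n\ge n_0}$. It is a compact space. Its points $w=(w_n)$ are called \emph{threads}, and we write $w_n=x_n+iy_n$. The constant thread $i\infty$ is denoted by $o$.

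The maps $P_n$ are $\frac12$-Lipschitz. So two threads at bounded distance for all large $n$ coincide. For the same reason, a sequence with $\dist(u_n,P_n(u_{n+1}))\le K$ for $n\ge n_1$ is \emph{shadowed}: it is within $2K$ of a unique thread for $n\ge n_1$.

By~\eqref{eq:cauchy}, the limit $\Pi(w)=\lim\Psi_n(w_n)$ exists and is uniform. We define
\[
H=\Pi(\M).
\]
By (Y4), every point of $\HH_n$ is at bounded distance from $P_n(\HH_{n+1})$. By shadowing, it is at bounded distance from the $n$-th coordinate of a thread. Hence $\Omega_n\to H$, which completes the proof of Theorem~\ref{thm:D}. By Theorem~\ref{thm:D}(ii), $H$ contains a critical point.

\begin{prop}\label{prop:homeo}
The maps $\Pi\colon\M\to H$ and $f\colon H\to H$ are homeomorphisms.
\end{prop}

\begin{proof}
By~\eqref{eq:cauchy} and Lemma~\ref{lem:small}, $\Pi(w)=0$ only for $w=o$. Suppose that $\Pi(w)=\Pi(w')=z\ne0$, and let $n$ be large. We bound $\dist(w_n,w_n')$.

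By~\eqref{eq:cauchy} and Koebe's theorem, there is $C_1$ such that if $y_n\ge C_1$, then $z\in\Omega_n$ and its coordinate is at bounded distance from $w_n$. This settles the case $y_n,y_n'\ge C_1$. Suppose instead that $y_n'\le C_1$. By Theorem~\ref{thm:bound}, $z$ is at bounded $\sigma_{10L_n}$-distance from $\partial\Omega_n$. By Corollary~\ref{cor:holes}(iii), $y_n$ is bounded too. The paths $\lambda_{n+1}\lambda_{n+2}\cdots$ of the two threads both end at $z$. They form an arch of two short arcs, and the Arch Lemma bounds $\dist(w_n,w_n')$. So $w=w'$.

For $|k|\le NL_n$, the maps $F_k$ of levels $n$ and $n+1$ are conjugate by $Y_n$. So they commute with $P_n$ up to a bounded error. Let $\Phi^k(w)$ be the thread that shadows $(F_k(w_n))_n$. Then
\begin{equation}\label{eq:Phi}
\Phi^k(w)_n=w_n+k\theta L_n+O(1)\qquad\text{whenever }|k|\le NL_n .
\end{equation}
Uniqueness of shadowing gives $\Phi^k\Phi^l=\Phi^{k+l}$. So $\Phi=\Phi^1$ is a bijection, and $f\circ\Pi=\Pi\circ\Phi$.
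\end{proof}

From now on we identify $H$ with $\M$.

\subsection{Rays}

By (Y1), the \emph{angle} $t(w)=\lim x_n/L_n\in\R/\Z$ exists for $w\ne o$, and $x_n=t(w)L_n+O(1)$. The angle is continuous, and $t(\Phi w)=t(w)+\theta$.

Let $w$ and $w'$ have the same angle. By (Y3), if $y'_{n+1}\ge y_{n+1}-K$ with $K\ge0$, then $y'_n\ge y_n-K/2-C$. Write $w'\preceq w$ if $\limsup(y_n'-y_n)>-\infty$. By the last estimate, this is equivalent to $y'_n\ge y_n-2C$ for all $n$. Also put $o\preceq w$ for all $w$. Then $\preceq$ is a closed relation on $\M$. It totally orders each \emph{ray}, by which we mean $o$ together with the threads of a given angle.

The set $[o,w]=\{w':w'\preceq w\}$ is connected. Indeed, the chains through the points of the vertical half-line above $w_m$, completed by $i\infty$ at the deeper levels, form with $o$ a continuum in $\prod\HH_n$. By (Y1) and (Y3), any Hausdorff limit of these continua as $m\to\infty$ lies in $[o,w]$. It contains $o$ and $w$. As the order is closed and total, a connected subset of $[o,w]$ that contains both ends is all of $[o,w]$. The same remark shows that $[o,w]$ depends continuously on $w$.

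Let $\mu$ be a Whitney map for $\M$: a continuous function on its compact subsets that vanishes on points and increases strictly under inclusion. Every compact metric space has one~\cite{Na}. Then
\begin{equation}\label{eq:chi}
\chi(w)=\mu([o,w])\,e^{2\pi it(w)},\qquad\chi(o)=0,
\end{equation}
is a homeomorphism of $H$ onto a compact star. In particular $H$ is contractible, so it does not separate the sphere. Thus $H$ is a hedgehog.

\subsection{The Siegel disk}

By (Y2), $y_n/L_n\ge y_{n+1}/L_{n+1}-C/L_n$. So the limit $h(w)=\lim y_n/L_n\in[0,\infty)$ exists for $w\ne o$.

\begin{lem}\label{lem:Siegel}
We have $\Delta\ne\emptyset$ if and only if $\theta$ is Brjuno. Moreover, $\Delta\setminus\{0\}=\{w\ne o:h(w)>0\}$.
\end{lem}

\begin{proof}
Since $\gamma_n\ge-C$, the limit $r=\lim r_n\in[0,\infty)$ exists. By (Y1) and (Y2), $c\log a_n-C\le\gamma_n\le C\log a_n$. So by~\eqref{eq:gamma}, $r>0$ if and only if $\sum L_n^{-1}\log L_{n+1}<\infty$.

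This is the Brjuno condition. Indeed, let $q^+$ be the convergent denominator that follows $q$. Then $L_n\asymp q_{n+1}$ and $L_{n+1}\asymp q_{n+1}^+$. The denominators that we skipped satisfy $q^+\le Cq$, so they make a finite contribution to $\sum q^{-1}\log q^+$.

If $r>0$, then by Proposition~\ref{prop:chart}, every limit of the maps $\psi_n$ linearizes $f$ on $\D$. So $\Delta$ exists and has conformal radius at least $r$. Conversely, suppose that $\Delta$ exists, with Riemann map $\psi$, where $\psi(0)=0$ and $\psi'(0)>0$. Repeat Step 1 of Proposition~\ref{prop:Y} with $a=1$ and with $\psi(e^{2\pi iw/L_n})$ in place of $\tilde\Psi$. It gives $\psi'(0)\le r_ne^{C/L_n}$. Hence $\psi'(0)=r$ and $\psi_n\to\psi$. If $r=0$, then $\psi_n\to0$.

If $h(w)>0$, then $\Pi(w)=\lim\psi_n(\zeta_n)$ with $|\zeta_n|\to e^{-2\pi h(w)}<1$. As $\Pi(w)\ne0$, this point lies in $\Delta$. Conversely, for $z\in\Delta\setminus\{0\}$, the points $\Psi_n^{-1}(z)$ form the tail of a thread with $h>0$.
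\end{proof}

\subsection{Endpoints}

Call a thread \emph{low} if its heights are bounded. A low thread is maximal in its ray, so it is an endpoint. Every critical point in $H$ is low, because it lies in no $\Omega_n$; see the proof of Proposition~\ref{prop:homeo}.

\begin{lem}\label{lem:low}
Let $h(w)=0$. For every large $n$ there is a thread $w'$ with $\dist(w_n,w_n')\le C$ and $\limsup y'_m\le C$. Moreover, $w$ is a limit of low threads from both sides of its ray.
\end{lem}

\begin{proof}
By (Y4), a point of bounded height at any level is close to the $P$-image of a point of height $b_1$ at the next level. By shadowing, it is therefore close to a low thread. This settles the case where $y_n$ is bounded.

Otherwise, let $U=\Psi_n(B(w_n,C_1))$ for a large constant $C_1$. Suppose that $U\subset\Omega_j(b_1)$ for all $j>n$. Then for $z\in U$, the points $\Psi_j^{-1}(z)$ form the tail of a thread. For the center of $U$ this thread is $w$, since a point $Y_j(u)$ with $\Im u>b_1$ has only one $P_j$-preimage. The holomorphic functions $\psi_j^{-1}\colon U\to\D$ converge to $e^{2\pi i(t+ih)}$, which has modulus $1$ at the center. So the angle is constant on $U$. For large $C_1$, this contradicts $x_n=tL_n+O(1)$.

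Hence some $z\in U$ has a first level $j>n$ with $z\notin\Omega_j(b_1)$. By (Y4), its level $j-1$ coordinate is close to the $P$-image of a point of height $b_1$. This gives $w'$ as before. Finally, by~\eqref{eq:Phi}, suitable iterates of $w'$ lie on either side of the ray of $w$ and remain at bounded distance from $w$ at level $n$.
\end{proof}

By invariance of domain, endpoints are not interior points of $H$. By Lemma~\ref{lem:low}, they are dense in $H\setminus\Delta$. So the interior of $H$ is $\Delta$.

\subsection{Proof of Theorem~\ref{thm:B}}

Extend $\eta_n$ to $\R$ with slope $1/2$ below $b_1$. It remains increasing, concave and $\frac12$-Lipschitz, and (Y3) holds for $P_n$. Put $\eta_{n,m}=\eta_n\circ\dots\circ\eta_{m-1}$. Then $\eta_{n,m}\ge-C$ on $[0,\infty)$, and every thread satisfies
\begin{equation}\label{eq:floor}
y_n\ge\eta_{n,m}(y_m).
\end{equation}
So for $w\ne o$, the decreasing limit $u_n(w)=\lim_m\eta_{n,m}(y_m)$ exists, and $u_n=\eta_n(u_{n+1})$. Any two such sequences are comparable termwise, and two bounded ones coincide. In particular, low threads have the smallest sequence $u$.

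We claim that if $u(w)\le u(w')$ and $h(w')=0$, then $w'\in\omega(w)$. Fix $n$, and let $m$ be large. For $j\le m$, let $\Gamma_j\subset\HH_j$ be the image of the circle of height $y_m$ in $\HH_m$. By~\eqref{eq:Phi}, every point of $\Gamma_n$ is at bounded distance from $\Phi^k(w)_n$ for some $k\in[L_m,3L_m]$. The maps $F_k$ also show that each $\Gamma_j$ is invariant under real translations up to a bounded error. So it suffices to show that the connected set $\Gamma_n$ has points of height at most $y'_n+C$ and points of height at least $y_n'-C$.

By translation invariance, $\min\Im\Gamma_j\le\eta_j(\min\Im\Gamma_{j+1})+C$. Hence
\[
\min\Im\Gamma_n\le\eta_{n,m}(y_m)+C\le u_n(w)+C+1\le y_n'+C+1 .
\]
For the other bound, take the low thread near $w'_n$ given by Lemma~\ref{lem:low}, and move its $m$-th coordinate vertically to height $y_m$. By (Y3), the image of this point at level $n$ has height at least $y_n'-C$. This proves the claim.

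In the Cremer case, $\omega(w)$ thus contains $[o,w]$, and in particular $o$. The set $H\setminus\Delta$ is closed and invariant, and points of $\Delta$ are recurrent. So the claim gives (i) and (iii).

Let $K$ be a hedgehog. If $K\subset\Omega_n$ for infinitely many $n$, then $K\subset H$. Otherwise $K$ meets $\partial\Omega_n$ for all large $n$. By invariance, it then comes within $Cs_n(z_\alpha)$ of the point $z_\alpha$, and so it contains a critical point that lies in $H$. Thus either $K\subset H$, or $K$ contains a critical point of $H$. A hedgehog that contains a critical point of $H$ contains $\partial H$ by (i). It omits $\infty$ and has connected complement, so it contains $H$. This proves (ii).\qed

\section{Jordan boundaries and the Herman condition}\label{s:Jordan}

It remains to show that $\partial\Delta$ meets each ray only once, and to decide when the rays continue beyond it. In \S\S\ref{ss:Jordan}--\ref{ss:Herman} we assume that $\theta$ is Brjuno.

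\subsection{The boundary of the Siegel disk}\label{ss:Jordan}

Let $w$ and $w'$ have the same angle, and let $y_m\le y_m'$. Then for $n\le m$,
\begin{equation}\label{eq:dom}
|y_n'-y_n|\le\eta_{n,m}(y_m')-\eta_{n,m}(y_m)+C_1 .
\end{equation}
This follows by downward induction on $n$. By~\eqref{eq:floor}, both heights at level $n+1$ are at least $\eta_{n+1,m}(y_m)$. By concavity, moving an interval down can only increase the increment of $\eta_n$ over it. So (Y3) reproduces~\eqref{eq:dom} with the error $C_1/2+C$, which is at most $C_1$ if $C_1$ is large.

Define
\[
v_n=\inf_{\eps>0}\ \limsup_{m\to\infty}\ \eta_{n,m}(\eps L_m).
\]
By~\eqref{eq:floor}, every thread with $h>0$ satisfies $y_n\ge v_n$. So $v_n$ is finite, and by continuity $y_n\ge v_n$ on $\overline\Delta$. Also $v_n=\eta_n(v_{n+1})$.

\begin{prop}\label{prop:Jordan}
The boundary $\partial\Delta$ is a Jordan curve that meets every ray exactly once. The following are equivalent: $H=\overline\Delta$; some low thread lies in $\overline\Delta$; the sequence $(v_n)$ is bounded.
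\end{prop}

\begin{proof}
Let $w$ and $w'$ have the same angle, with $h(w)=h(w')=0$. Since $y_m$ and $y_m'$ are $o(L_m)$,
\[
\limsup_m\ \eta_{n,m}\big(\max(y_m,y_m')\big)\le v_n .
\]
If both threads lie in $\partial\Delta$, then also $\eta_{n,m}(\min(y_m,y'_m))\ge\eta_{n,m}(v_m)=v_n$. By~\eqref{eq:dom}, $|y_n-y_n'|\le C_1$ for all $n$, so $w=w'$. Thus $t\colon\partial\Delta\to\R/\Z$ is a continuous injection. Its image is closed and invariant under the rotation by $\theta$, so $t$ is a homeomorphism.

If $(v_n)$ is bounded, the same argument applies to any two threads on a ray with $h=0$, because $\eta_{n,m}\ge-C$ on $[0,\infty)$. So each ray has just one point outside $\Delta$, and $H=\overline\Delta$. If $H=\overline\Delta$, then all low threads lie in $\overline\Delta$. If one low thread lies in $\overline\Delta$, then $v_n\le y_n$ is bounded.
\end{proof}

\subsection{The Herman condition}\label{ss:Herman}

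Let $\theta_0$ be the fractional part of $\theta$, let $\theta_{k+1}$ be the fractional part of $1/\theta_k$, and put $\beta_k=\theta_0\cdots\theta_{k-1}$. Define
\[
\mathbf B_k=\beta_k^{-1}\sum_{l\ge k}\beta_l\log\frac1{\theta_l},\qquad
\mathbf r_k(y)=\begin{cases}e^y,&y\le\log(1/\theta_k),\\ \theta_k^{-1}\big(y-\log(1/\theta_k)+1\big),&y\ge\log(1/\theta_k).\end{cases}
\]
We use Yoccoz's characterization~\cite[\S2.5]{Y02}: a Brjuno number $\theta$ is \emph{Herman} if and only if for every $k$ there is $l\ge k$ with
\[
R_{k,l}:=\mathbf r_{l-1}\circ\dots\circ\mathbf r_k(0)\ \ge\ \mathbf B_l .
\]

\begin{lem}\label{lem:Herman}
The sequence $(v_n)$ is bounded if and only if $\theta$ is Herman.
\end{lem}

\begin{proof}
Put $\xi_k=\max(\mathbf r_k^{-1},0)$ on $[0,\infty)$. Then
\[
\xi_k(y)=\theta_ky+\log^+\min(y,1/\theta_k)+O(1),\qquad\xi_k(y)\le\max(y-1,0).
\]
Define $\hat v_k=\inf_{\eps>0}\limsup_l\xi_k\circ\dots\circ\xi_{l-1}(\eps/\beta_l)$, so that $\hat v_k=\xi_k(\hat v_{k+1})$.

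Write $L_n=1/\beta_{k_n}$ and $\hat\eta_n=\xi_{k_n}\circ\dots\circ\xi_{k_{n+1}-1}$. This composition has boundedly many factors, and $\theta_k\ge1/1000$ in all of them except the last. Hence $\hat\eta_n$ satisfies the two-sided estimate of (Y2) on $[0,\infty)$, with $\log^+$ in place of $\log$. So does $\max(\eta_n,0)$, and replacing $\eta_n$ by this function changes $v_n$ by $O(1)$.

For any two nonnegative functions $\eta$, $\hat\eta$ with this estimate, we have
\[
\eta(My+M')\le M\hat\eta(y)+M',
\]
provided $M$ is large and $M'$ is large in terms of $M$. Iterating this inequality in both directions, we see that $(v_n)$ is bounded if and only if $(\hat v_{k_n})$ is. Since $\xi_k(y)\le\max(y-1,0)$, this happens if and only if all $\hat v_k$ vanish.

Suppose that $R_{k,l}\ge\mathbf B_l$. Then $R_{k,l+1}-\mathbf B_{l+1}=(R_{k,l}-\mathbf B_l+1)/\theta_l$. By induction, $R_{k,l'}\ge\beta_l/\beta_{l'}$ for all $l'>l$. Hence $\hat v_k=0$.

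Conversely, suppose that $\hat v_{k+1}=0$. As $R_{k,k+1}=1$, there is $\eps>0$ with $R_{k,l}\ge\eps/\beta_l$ for all large $l$. Since $\beta_l\mathbf B_l\to0$, we get $R_{k,l}\ge\mathbf B_l$ for large $l$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:C} and~\ref{thm:A}}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $\chi$ from~\eqref{eq:chi}. Critical points in $H$ are low, so they are endpoints. If $\theta$ is Brjuno, then by Proposition~\ref{prop:Jordan}, $\chi(\partial\Delta)$ is the graph of a positive continuous function of the angle. We divide $\chi$ by this function. Since $h$ is monotone on each ray, we then have $\chi(\Delta)=\D$. Proposition~\ref{prop:Jordan} and Lemma~\ref{lem:Herman} give (a). They also show that in case (b) no low thread, and hence no critical point, lies in $\overline\Delta$.

Put $\ell=R-1$ in case (b) and $\ell=R$ in case (c). This function is upper semicontinuous because the star is compact. The sets $\{\ell>0\}$ and $\{\ell=0\}$ are invariant under the rotation, so each is empty or dense. The first contains the angles of the low threads. Lemma~\ref{lem:low} gives the two-sided approximation for $0<r\le\ell(t)$. If $\ell$ never vanished, then by Baire's theorem $\ell\ge\eps>0$ on some interval, and the approximation would fail there for $r=\eps/2$. So the zeros of $\ell$ are dense, which also gives the approximation for $r=0$.
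\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Pass to an iterate that fixes the rotation domain. For a Siegel disk, apply Lemma~\ref{lem:Siegel} and Proposition~\ref{prop:Jordan}.

For a Herman ring $\mathcal R$ we use Shishikura's surgery~\cite{Sh}. Let $K$ be a component of $\partial\mathcal R$, and let $\Gamma\subset\mathcal R$ be an invariant analytic curve. Let $U^+\supset K$ and $U^-$ be the two sides of $\Gamma$. Extend the linearizing parametrization of $\Gamma$ to a quasiconformal map $\phi\colon\overline\D\to\overline{U^-}$. On $U^-$, replace $f$ by the $\phi$-conjugate of the rotation.

The new map is quasiregular. It preserves a bounded conformal structure, namely the one given by $\phi$ on $U^-$, pulled back to the preimages of $U^-$, and standard elsewhere. So it is quasiconformally conjugate to a rational map. This map has degree at least two, since otherwise $f(U^+)\subset U^+$ and $K$ would lie in the Fatou set of $f$.

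The image of $U^-\cup\mathcal R$ lies in a Siegel disk of the new map. It is the whole Siegel disk, since otherwise $K$ would have a small $f$-invariant neighborhood. Hence $K$ is homeomorphic to the boundary of a Siegel disk of a rational map, which is a Jordan curve.
\end{proof}

\appendix
\section{Distortion estimates}

\begin{enumerate}[label=\upshape(A\arabic*),leftmargin=*]
\item \emph{Let $\phi\colon B(w,\rho)\to\wC$ be univalent, and let $|w'-w|\le\rho/2$. Then}
\[
\frac{\phi'(w)\phi'(w')(w-w')^2}{(\phi(w)-\phi(w'))^2}=1+O\big(|w-w'|^2/\rho^2\big).
\]
\emph{If $\phi(w+\zeta)=\zeta+O(\zeta^3)$, then $1/\phi(w+\zeta)=1/\zeta+O(|\zeta|/\rho^2)$ for $|\zeta|\le3\rho/4$.}

The second statement follows from the area theorem. The expression in the first is M\"obius invariant, and in this normalization it equals $-\zeta^2(1/\phi)'$.

\item \emph{An $L$-periodic holomorphic function on $\{y>b\}$, $b<L$, that vanishes at $i\infty$ and is bounded by $K\min(y,L)^{-2}$ is $O(Ky^{-2})$.}

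For $y\ge L$, apply the Schwarz lemma in the variable $e^{2\pi iw/L}$.

\item \emph{For a proper holomorphic map of degree at most $m$ between simply connected hyperbolic domains, each component of the preimage of a hyperbolic ball of radius $r\le r_0$ has hyperbolic diameter at most $C(m,r_0)r^{1/m}$.}

The modulus of a Blaschke product is the product of the pseudo-hyperbolic distances to its zeros. So the set where it is less than $t$ is covered by $m$ pseudo-hyperbolic balls of radius $t^{1/m}$.

\item \emph{Let $X$ have hyperbolic metric $\sigma$, and let $\phi\colon\D\to X$ be univalent. Then the density of $\phi^*\sigma$ varies by at most a factor $C(\rho)$ on $\{|\zeta|\le\rho\}$, $\rho<1$.}

Lift $\phi$ to a univalent self-map of $\D$ that fixes $0$, and apply the Koebe and Schwarz lemmas.

\item \emph{For every $\eps>0$ there is $\delta>0$ with the following property. If $X\subset\C$ has hyperbolic density $\sigma$ and $\rho\,\sigma(z)\le\delta$, then $B(z,\rho/\eps)$ minus one disk of radius $\eps\rho$ lies in $X$, and $\rho\,\sigma\le\eps$ there.}

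Compare $X$ with a twice punctured plane. For any $A$ and small $\delta$, the set $B(z,A\rho)\setminus X$ has diameter at most $\rho/A$. Now compare $X$ with the resulting annulus or disk.

\item \emph{Let $z\in X'\subset X$, and let $\rho$ be the hyperbolic distance in $X$ from $z$ to $X\setminus X'$. Then $\sigma_{X'}(z)/\sigma_X(z)\le\coth(\rho/2)$. If $\rho\le\rho_0$, this ratio is at least $1+c(\rho_0)\rho^{-1/2}$.}

Lift to the universal cover of $X$, and compare with a ball and with a punctured disk. The latter gives the lower bound $(1-t^2)/(2t\log(1/t))$, where $t=\tanh(\rho/2)$.
\end{enumerate}

\begin{thebibliography}{BCR}
\small
\bibitem[AO]{AO} J.~Aarts and L.~Oversteegen, \emph{The geometry of Julia sets}, Trans. Amer. Math. Soc. 338 (1993).
\bibitem[BS]{BS} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. 6 (2001).
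\bibitem[BCR]{BCR} X.~Buff, A.~Ch\'eritat and P.~Roesch, \emph{Biggest bounded type Siegel disks of monic polynomials include those that stick to all critical points}, arXiv:2606.24833.
\bibitem[CJY]{CJY} L.~Carleson, P.~Jones and J.-C.~Yoccoz, \emph{Julia and John}, Bol. Soc. Brasil. Mat. 25 (1994).
\bibitem[Ch]{Ch} D.~Cheraghi, \emph{Topology of irrationally indifferent attractors}, arXiv:1706.02678.
\bibitem[Cher]{Cher} A.~Ch\'eritat, \emph{Relatively compact Siegel disks with non-locally connected boundaries}, Math. Ann. 349 (2011).
\bibitem[D83]{D83} A.~Douady, \emph{Syst\`emes dynamiques holomorphes}, Ast\'erisque 105--106 (1983).
\bibitem[D87]{D87} A.~Douady, \emph{Disques de Siegel et anneaux de Herman}, Ast\'erisque 152--153 (1987).
\bibitem[DLZ]{DLZ} D.~Dudko, Y.~Luo and R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.
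\bibitem[DL]{DL} D.~Dudko and M.~Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, preprint (2022).
\bibitem[Lim]{Lim} W.~R.~Lim, \emph{Lebesgue measure of the postcritical set of neutral quadratic polynomials}, arXiv:2609.35563.
\bibitem[Ma]{Ma} R.~Ma\~n\'e, \emph{On a theorem of Fatou}, Bol. Soc. Brasil. Mat. 24 (1993).
\bibitem[Na]{Na} S.~Nadler, \emph{Hyperspaces of Sets}, Marcel Dekker, 1978.
\bibitem[PM]{PM} R.~P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math. 179 (1997).
\bibitem[PZ04]{PZ04} C.~L.~Petersen and S.~Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004).
\bibitem[PZ24]{PZ24} C.~L.~Petersen and S.~Zakeri, \emph{Buff forms and invariant curves of near-parabolic maps}, arXiv:2412.17125.
\bibitem[Sh]{Sh} M.~Shishikura, \emph{On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).
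\bibitem[SY]{SY} M.~Shishikura and F.~Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, J. Eur. Math. Soc. (2025).
\bibitem[St]{St} K.~Strebel, \emph{Quadratic Differentials}, Springer, 1984.
\bibitem[Ye]{Ye} Z.~Ye, \emph{Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems}, arXiv:2609.23834.
\bibitem[Y95]{Y95} J.-C.~Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque 231 (1995).
\bibitem[Y02]{Y02} J.-C.~Yoccoz, \emph{Analytic linearization of circle diffeomorphisms}, in Lecture Notes in Math. 1784, Springer, 2002.
\bibitem[Za]{Za} S.~Zakeri, \emph{Dynamics of cubic Siegel polynomials}, Comm. Math. Phys. 206 (1999).
\bibitem[Zh11]{Zh11} G.~Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. 185 (2011).
\bibitem[Zh12]{Zh12} G.~Zhang, \emph{Polynomial Siegel disks are typically Jordan domains}, preprint (2012).
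\end{thebibliography}

\end{document}
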